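\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,esint}
\usepackage[colorlinks=true]{hyperref}
\usepackage{thmtools,thm-restate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{definition*}{Definition}
\newtheorem*{question*}{Question}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title{The sharp Gehring exponent of quasiminimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

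\begin{abstract}
We determine the optimal integrability of the gradient of a quasiminimizer of the $p$-energy in every dimension. If $u\colon\Omega\to\R^m$, $\Omega\subset\R^n$, is a $Q$-quasiminimizer, then $Du$ is locally in weak $L^q$, where $q>p$ solves $(1-1/q)^p=Q(1-p/q)$. For all $n,m\ge 1$, $p>1$, and $Q>1$, there is a $Q$-quasiminimizer whose gradient is not locally in $L^q$. The critical exponent is therefore the one found on intervals by D'Apuzzo, Martio, and Sbordone, and it depends on neither $n$ nor $m$.

The proof rests on a rising sun lemma for gradients: a Sobolev map agrees with a map satisfying $|Dg|\le t$ outside a set on which the norm of its own gradient has average at least $t$. We also obtain estimates below the critical exponent for inhomogeneous problems and up to a $C^1$ boundary, and an explicit integrability exponent for quasiregular curves.
\end{abstract}

\maketitle
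\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

A basic theorem of Giaquinta and Giusti \cite{GG82,GG84} asserts that regularity can be obtained from comparison of energies alone, without an Euler--Lagrange equation: \emph{if a map minimizes the $p$-energy up to a fixed multiplicative constant, then its gradient is locally integrable to a power larger than $p$}. This is the variational form of Gehring's higher integrability theorem for quasiconformal mappings \cite{Geh73}.

We recall the class of maps in question. Throughout, $1<p<\infty$, $Q>1$, the set $\Omega\subset\R^n$ is open, and $|A|$ is the Hilbert--Schmidt norm of a matrix $A$.

\begin{definition*}
A map $u\in W^{1,p}_{\loc}(\Omega,\R^m)$ is a \emph{$Q$-quasiminimizer of the $p$-energy} if
\begin{equation}\label{eq:qm}
\int_{\spt\varphi}|Du|^p\le Q\int_{\spt\varphi}|Du+D\varphi|^p
\end{equation}
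for every $\varphi\in W^{1,p}(\Omega,\R^m)$ with compact support in $\Omega$.
\end{definition*}

Examples include local minimizers of integrals $\int\mathcal F(x,u,Du)$ with $|\xi|^p\le\mathcal F(x,y,\xi)\le Q|\xi|^p$, where $\mathcal F$ need not be convex or differentiable. Solutions of uniformly elliptic equations in divergence form and quasiregular mappings are also quasiminimizers. In general, however, no equation is available.

For $n=1$ the best exponent is known. In this case \eqref{eq:qm} gives the reverse H\"older inequality
\begin{equation}\label{eq:RH}
\fint_I |u'|^p\le Q\left(\fint_I|u'|\right)^p
\end{equation}
on all intervals $I$. The sharp self-improvement of \eqref{eq:RH} is due to D'Apuzzo and Sbordone \cite{DS90} for monotone weights and to Korenovskii \cite{Kor92} in general. Martio and Sbordone \cite{MS07} developed the resulting theory of one-dimensional quasiminimizers. The critical exponent is the unique solution $q=q(p,Q)\in(p,\infty)$ of
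\begin{equation}\label{eq:q}
\left(1-\frac1q\right)^p=Q\left(1-\frac pq\right),
\end{equation}
and the function $x\mapsto x^{1-1/q}$ on $(0,1)$ is extremal.

For $n\ge 2$, the classical proof combines the Caccioppoli and Sobolev--Poincar\'e inequalities with a covering argument, and constants are lost at each step. Sharp forms of Gehring's lemma are known for weights satisfying \eqref{eq:RH} on all rectangles, see Kinnunen \cite{Kin94}, but \eqref{eq:qm} does not provide such an inequality. To our knowledge, the following problem has been open in every dimension $n\ge2$, even for $p=2$ and $m=1$.

\begin{question*}[Gehring's problem for quasiminimizers]
For which $r>p$ does every $Q$-quasiminimizer $\Omega\to\R^m$ of the $p$-energy belong to $W^{1,r}_{\loc}(\Omega,\R^m)$?
\end{question*}

\subsection{The sharp exponent}

We show that the answer is $r<q(p,Q)$ in all dimensions, and that a weak type estimate holds at the endpoint.

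\begin{restatable}{theorem}{mainthm}\label{thm:main}
Let $u\colon\Omega\to\R^m$ be a $Q$-quasiminimizer of the $p$-energy and let $q=q(p,Q)$. Then, for every ball $B$ with $2\overline B\subset\Omega$ and every $\lambda>0$,
\[
\frac{|\{x\in B\colon |Du(x)|>\lambda\}|}{|B|}\le \frac{C}{\lambda^{q}}\left(\fint_{2B}|Du|^p\right)^{q/p},
\]
where $C=C(n,p,Q)$. In particular, $u\in W^{1,r}_{\loc}(\Omega,\R^m)$ for all $r<q$.
\end{restatable}

The extremal $x^{1-1/q}$ is singular only at a boundary point, so it does not show that an interior estimate is optimal. For this we use a different example.

\begin{restatable}{theorem}{sharpthm}\label{thm:sharp}
For all $n,m\ge1$, there is a $Q$-quasiminimizer $u\colon\R^n\to\R^m$ of the $p$-energy with $\Z^n$-periodic gradient for which
\[
|\{x\in(0,1)^n\colon |Du(x)|>\lambda\}|\ge\tfrac12\lambda^{-q(p,Q)}
\quad\text{for all }\lambda\ge1.
\]
In particular, $u\notin W^{1,q(p,Q)}_{\loc}(\R^n,\R^m)$.
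\end{restatable}

\begin{remark*}
For the Dirichlet energy,
\[
q(2,Q)=1+\sqrt{\frac{Q}{Q-1}}.
\]
By comparison, solutions of a planar equation $\Div(A(x)\nabla u)=0$, where $A(x)$ is symmetric with eigenvalues in $[1,Q]$, are $Q$-quasiminimizers with critical exponent $2\sqrt Q/(\sqrt Q-1)$; see Astala \cite{Ast94} and Leonetti and Nesi \cite{LN97}. As $Q\to1$, the two exponents have the different orders $(Q-1)^{-1/2}$ and $(Q-1)^{-1}$. The sharp linear theory is governed by the Beurling--Ahlfors transform, whose $L^p$-norm was recently computed by Agazzi et al.\ \cite{A+26}.
\end{remark*}

\subsection{A rising sun lemma for gradients}

On the line, no constants are lost because Riesz's rising sun lemma covers the set $\{|u'|>t\}$ by disjoint intervals on which $|u'|$ has average exactly $t$. Replacing $u$ by an affine map on each of these intervals gives a competitor with slope at most $t$. The main step of our proof is that a competitor with the same two bounds exists in every dimension.

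Let $\T=\R^n/\Z^n$. For a linear map $L\colon\R^n\to\R^m$, we write $W^{1,r}_L$ for the class of maps $f\colon\R^n\to\R^m$ with $f-L\in W^{1,r}(\T,\R^m)$. Gradients and differences of such maps are defined on $\T$.

\begin{restatable}{theorem}{sunthm}\label{thm:sun}
Let $f\in W^{1,1}_L$, and let $t>0$ satisfy $t\ge|L|$. Then there exists $g\in W^{1,\infty}_L$ such that $|Dg|\le t$ almost everywhere and the set $E=\{x\in\T\colon f(x)\ne g(x)\}$ satisfies
\begin{equation}\label{eq:sun}
t\,|E|\le\int_E|Df|.
\end{equation}
If $L=0$ and $f$ is odd in $x_n$, then $g$ may be chosen odd in $x_n$.
\end{restatable}

Lipschitz truncation by maximal functions is a standard tool since the work of Acerbi and Fusco \cite{AF84}, and Lewis \cite{Lew93} used it to prove self-improvement of integrability. That construction loses dimensional constants in both bounds. We take instead the $L^2$-projection of $f$ onto the convex set $\{|Dg|\le t\}$. This constraint is familiar from sandpile models; see e.g.\ Evans, Feldman, and Gariepy \cite{EFG97}. Inequality \eqref{eq:sun} follows from a Bochner type identity for systems with the structure studied by Uhlenbeck \cite{Uhl77}. The idea of replacing a Calder\'on--Zygmund decomposition by a variational inequality appears, with a different obstacle problem, in the work of Ouyang, Spector, and Stockdale \cite{OSS26} on Riesz transforms.

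For periodic gradients, Theorem \ref{thm:sun} yields a monotonicity formula in which the dimensions play no role. Given a non-negative $h\in L^p(\T)$, we define its \emph{excess above the level $\tau>0$} by
\[
\cE_h(\tau)=\int_{\{h>\tau\}}\left(h^p-p\tau^{p-1}h+(p-1)\tau^p\right).
\]

\begin{restatable}{theorem}{monothm}\label{thm:mono}
Let $u\in W^{1,p}_L$ be a $Q$-quasiminimizer of the $p$-energy in $\R^n$, and let $q=q(p,Q)$. Then $\tau\mapsto\tau^{q-p}\cE_{|Du|}(\tau)$ is non-increasing for $\tau>(1-1/q)|L|$.
\end{restatable}

Theorem \ref{thm:main} follows from a localized version of this formula.

\subsection{Inhomogeneous problems and boundary values}

Lower order terms and boundary data lead to the more general condition
\begin{equation}\label{eq:qmG}
\int_{\spt\varphi}|Du|^p\le Q\int_{\spt\varphi}|Du+D\varphi|^p+\int_{\spt\varphi}G^p,
\end{equation}
where $G\ge0$ is a given function and $\varphi$ is as in \eqref{eq:qm}. The range of exponents is unchanged.

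\begin{restatable}{theorem}{inhomthm}\label{thm:inhom}
Let $p\le r<q(p,Q)$, and suppose that $u\in W^{1,p}_{\loc}(\Omega,\R^m)$ satisfies \eqref{eq:qmG} with $G\in L^r_{\loc}(\Omega)$. Then, for every ball $B$ with $2\overline B\subset\Omega$,
\[
\left(\fint_B|Du|^r\right)^{1/r}\le C\left(\fint_{2B}|Du|^p\right)^{1/p}+C\left(\fint_{2B}G^r\right)^{1/r},
\]
where $C=C(n,p,Q,r)$.
\end{restatable}

\begin{restatable}{theorem}{bdrythm}\label{thm:boundary}
Let $p\le r<q(p,Q)$ and let $\Omega$ be a bounded $C^1$ domain. Suppose that $u\in W^{1,p}(\Omega,\R^m)$ satisfies \eqref{eq:qmG} with $G\in L^r(\Omega)$, and that $u-v\in W^{1,p}_0(\Omega,\R^m)$ for some $v\in W^{1,r}(\Omega,\R^m)$. Then $u\in W^{1,r}(\Omega,\R^m)$.
\end{restatable}

\subsection{An application to quasiregular curves}

Let $2\le n\le m$ and let $\omega\in\Lambda^n\R^m$ be a calibration, that is, an $n$-covector of comass one. Following Pankka \cite{Pan20}, we call $F\in W^{1,n}_{\loc}(\Omega,\R^m)$ a \emph{$K$-quasiregular $\omega$-curve} if $\|DF\|^n\le K\star F^*\omega$ almost everywhere, where $\|\cdot\|$ denotes the operator norm. Onninen and Pankka \cite{OP21} proved higher integrability for these maps, and Ikonen \cite[Theorem 1.6]{Iko24} showed that the exponent can be chosen to depend only on $n$ and $K$. We obtain an explicit exponent, which tends to infinity as $K\to1$.

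\begin{restatable}{corollary}{curvecor}\label{cor:curves}
For $K>1$, the differential of a $K$-quasiregular $\omega$-curve is locally in weak $L^{q(n,K)}$.
\end{restatable}

We do not claim that this exponent is optimal for curves. Radial stretchings only show that it cannot be replaced by a number larger than $nK/(K-1)$.

\subsection*{Organization of the article}

Section \ref{sec:prelim} contains elementary facts on the exponent $q$ and on test maps. Theorem \ref{thm:sun} is proved in Section \ref{sec:sun} and Theorem \ref{thm:mono} in Section \ref{sec:mono}. In Section \ref{sec:local} we localize the argument and prove Theorems \ref{thm:inhom}, \ref{thm:main}, and \ref{thm:boundary}, in this order. The example of Theorem \ref{thm:sharp} is constructed in Section \ref{sec:example}, and Section \ref{sec:curves} treats quasiregular curves.

\section{Preliminaries}\label{sec:prelim}

\subsection{The critical exponent}

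Consider the strictly convex function
\[
\psi\colon[0,\infty)\to\R,\qquad \psi(s)=s^p-Q\bigl(1+p(s-1)\bigr).
\]
We have $\psi(1-1/p)>0$, $\psi(1)<0$, and $\psi(s)\to\infty$ as $s\to\infty$. Hence $\psi$ has exactly two zeros, $\beta\in(1-1/p,1)$ and $\beta'>1$. It is negative between them and positive outside $[\beta,\beta']$. Equation \eqref{eq:q} reads $\psi(1-1/q)=0$, so it has exactly one solution $q>p$, and
\begin{equation}\label{eq:beta}
\beta=1-\frac1q,\qquad (q-p)Q=q\beta^p.
\end{equation}
The map $q\mapsto(1-1/q)^p/(1-p/q)$ is thus a continuous bijection $(p,\infty)\to(1,\infty)$. It follows that $q(p,Q)$ is continuous and decreasing in $Q$ and tends to infinity as $Q\to1$.

\subsection{Test maps}

We first replace the support of the test map by the set on which it does not vanish. For scalar functions the equivalence of these formulations is well known; see e.g.\ \cite{Bjo06}. We use repeatedly that the gradient of a Sobolev map vanishes almost everywhere on its zero set.

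\begin{lemma}\label{lem:test}
Suppose that $u\in W^{1,p}_{\loc}(\Omega,\R^m)$ satisfies \eqref{eq:qmG} with $G\in L^p_{\loc}(\Omega)$. Then
\begin{equation}\label{eq:test}
\int_{\{\varphi\ne0\}}|Du|^p\le \int_{\{\varphi\ne0\}}\left(Q|Du+D\varphi|^p+G^p\right)
\end{equation}
for every $\varphi\in W^{1,p}(\Omega,\R^m)$ with compact support in $\Omega$.
\end{lemma}

\begin{proof}
Suppose first that $\varphi$ is Lipschitz. For $\delta>0$, let $\varphi_\delta=(|\varphi|-\delta)_+\varphi/|\varphi|$, with $\varphi_\delta=0$ where $\varphi=0$. Then
\[
\{|\varphi|>\delta\}\subset\spt\varphi_\delta\subset\{|\varphi|\ge\delta\},
\]
and $\varphi_\delta\to\varphi$ in $W^{1,p}$ as $\delta\to0$ by dominated convergence. We apply \eqref{eq:qmG} to $\varphi_\delta$ and let $\delta\to0$.

For general $\varphi$, there are Lipschitz maps $\varphi_j$ with $\varphi_j\to\varphi$ in $W^{1,p}$ and $|\{\varphi_j\ne\varphi\}|\to0$; see \cite[Section 6.6.3]{EG92}. After multiplication by a cutoff function equal to one near $\spt\varphi$, they are supported in a fixed compact subset of $\Omega$. The characteristic functions of the sets $\{\varphi_j\ne0\}$ converge in measure to that of $\{\varphi\ne0\}$, so \eqref{eq:test} passes to the limit.
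\end{proof}

In the absence of an equation, a weight cannot be inserted into \eqref{eq:test} directly. The next lemma does this by averaging over thin cutoff layers, which keeps the constant $Q$ in the main term.

\begin{lemma}\label{lem:weight}
Let $u$ and $G$ be as in Lemma \ref{lem:test}, let $\eta\in C_c^\infty(\Omega)$ satisfy $0\le\eta\le1$, and let $\varphi\in W^{1,p}_{\loc}(\{\eta>0\},\R^m)$. Denote $S_\sigma=\{\eta>\sigma\}\cap\{\varphi\ne0\}$ for $\sigma\ge0$. Then, for $0<\delta<1$,
\begin{align*}
\int_{S_0}\eta^p|Du|^p
&\le (Q+C\delta)\int_{S_\delta}\eta^p|Du+D\varphi|^p+\int_{S_0}G^p\\
&\quad+C\delta\int_{S_0}|Du|^p+C\delta^{1-p}\int_{S_\delta}|\nabla\eta|^p|\varphi|^p,
\end{align*}
where $C=C(p,Q)$.
\end{lemma}

\begin{proof}
For $\sigma\in(\delta,1)$, let
\[
\zeta_\sigma=\min\left\{1,\frac{(\eta-\sigma)_+}{\delta\sigma}\right\}
\quad\text{and}\quad
\Lambda_\sigma=S_\sigma\cap\{\eta<(1+\delta)\sigma\}.
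\]
The map $\zeta_\sigma\varphi$ has compact support and $\{\zeta_\sigma\varphi\ne0\}=S_\sigma$. Almost everywhere on $S_\sigma\setminus\Lambda_\sigma$ we have $D(\zeta_\sigma\varphi)=D\varphi$. On $\Lambda_\sigma$ we have $\eta<2\sigma$, and hence
\[
|Du+D(\zeta_\sigma\varphi)|\le H\coloneqq|Du|+|Du+D\varphi|+\frac{2|\nabla\eta||\varphi|}{\delta\eta}.
\]
By \eqref{eq:test},
\[
\int_{S_\sigma}|Du|^p\le\int_{S_\sigma}\left(Q|Du+D\varphi|^p+G^p\right)+Q\int_{\Lambda_\sigma}H^p.
\]
We integrate this over $\sigma\in(\delta,1)$ against the measure $p\sigma^{p-1}\,d\sigma$. For $x\in S_\delta$, the set of those $\sigma$ for which $x\in S_\sigma$ has measure $\eta(x)^p-\delta^p$. The set of those $\sigma$ for which $x\in\Lambda_\sigma$ has measure at most $(1-(1+\delta)^{-p})\eta(x)^p\le p\delta\eta(x)^p$. Thus
\[
\int_{S_0}(\eta^p-\delta^p)_+|Du|^p\le\int_{S_\delta}\eta^p\left(Q|Du+D\varphi|^p+G^p+pQ\delta H^p\right).
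\]
Since $\eta^p\le(\eta^p-\delta^p)_++\delta$, expanding $H^p$ gives the assertion.
\end{proof}

\section{The rising sun lemma for gradients}\label{sec:sun}

We approximate the projection onto $\{|Dg|\le t\}$ by solutions of uniformly elliptic systems. Call a function $[0,\infty)\to[0,\infty)$ \emph{admissible} if it is smooth, non-decreasing, and constant both near $0$ and near $\infty$. If $a$ is admissible, then $\xi\mapsto a(|\xi|)\xi$ is a smooth and globally Lipschitz map on $\R^{m\times n}$. All integrals in this section are over $\T$ unless stated otherwise.

\subsection{A Bochner type inequality}

\begin{lemma}\label{lem:bochner}
Let $f\in W^{1,2}_L$, let $a$ be admissible with $a(0)>0$, and set $W(\xi)=\int_0^{|\xi|}a(s)s\,ds$. Then the functional
\[
g\mapsto\int\tfrac12|g-f|^2+W(Dg)
\]
has a unique minimizer $g$ in $W^{1,2}_L$. It satisfies $Dg\in W^{1,2}(\T)$ and
\begin{equation}\label{eq:EL}
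g-f=\Div\bigl(a(|Dg|)Dg\bigr)
\end{equation}
almost everywhere. Moreover, for every admissible function $b$,
\begin{equation}\label{eq:bochner}
\int b(|Dg|)\,\langle Dg,Df-Dg\rangle\ge\int a(|Dg|)\,b(|Dg|)\,|D^2g|^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $V(\xi)=\nabla W(\xi)=a(|\xi|)\xi$. The matrix $DV(\xi)=a(|\xi|)I+a'(|\xi|)\,\xi\otimes\xi/|\xi|$ is bounded and at least $a(0)I$. Hence the functional is coercive and strictly convex. Its unique minimizer $g$ satisfies
\begin{equation}\label{eq:weakEL}
\int\langle f-g,\phi\rangle=\int\langle V(Dg),D\phi\rangle
\quad\text{for }\phi\in W^{1,2}(\T,\R^m).
\end{equation}
Let $d$ be a difference quotient operator in a coordinate direction. Subtracting \eqref{eq:weakEL} from its translate and testing with the periodic map $dg$, we obtain
\[
a(0)\int|D(dg)|^2\le\int\langle df-dg,dg\rangle\le\frac14\int|df|^2\le\frac14\int|Df|^2.
\]
Thus $Dg$ and $V(Dg)$ belong to $W^{1,2}(\T)$, and \eqref{eq:EL} holds. We may also differentiate \eqref{eq:weakEL} to get
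\[
\int\langle\partial_kf-\partial_kg,\phi\rangle=\int\langle\partial_k(V(Dg)),D\phi\rangle
\quad\text{for }\phi\in W^{1,2}(\T,\R^m).
\]

Write $\rho=|Dg|$, choose $\phi=b(\rho)\partial_kg$, and sum over $k$. The left side becomes the left side of \eqref{eq:bochner}. With $a$, $b$, and their derivatives evaluated at $\rho$, the integrand on the right is
\[
\sum_{j,k}\bigl\langle a\,\partial_j\partial_kg+a'\,\partial_k\rho\,\partial_jg,\ b\,\partial_j\partial_kg+b'\,\partial_j\rho\,\partial_kg\bigr\rangle.
\]
Since $\sum_k\langle\partial_j\partial_kg,\partial_kg\rangle=\rho\,\partial_j\rho$, this equals
\[
ab\,|D^2g|^2+(a'b+ab')\,\rho\,|\nabla\rho|^2+a'b'\Bigl|\sum_j\partial_j\rho\,\partial_jg\Bigr|^2.
\]
All three terms are non-negative, which proves \eqref{eq:bochner}.
\end{proof}

\subsection{Construction of the truncation}

\sunthm*

\begin{proof}[Proof of Theorem \ref{thm:sun}]
It suffices to find $g\in W^{1,\infty}_L$ and a measurable function $\theta\colon\T\to[0,1]$ such that $|Dg|\le t$, $\int(f-g)=0$, and
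\begin{equation}\label{eq:theta}
\int(1-\theta)|f-g|=0,\qquad\int\theta\,(|Df|-t)\ge0.
\end{equation}
Indeed, in this case $\theta=1$ almost everywhere on $E$, while $|Df|=|Dg|\le t$ almost everywhere outside $E$. Therefore
\[
\int_E(|Df|-t)\ge\int\theta\,(|Df|-t)\ge0.
\]

\emph{Step 1: $f\in W^{1,2}_L$.} For $0<\eps<\min\{1,t\}$, choose admissible functions $a_\eps$ and $b_\eps$ with
\begin{align*}
a_\eps&=\eps\ \text{ on }[0,t], & a_\eps&=1/\eps\ \text{ on }[t+\eps,\infty),\\
b_\eps&=0\ \text{ on }[0,t-\eps], & b_\eps&=1\ \text{ on }[t,\infty).
\end{align*}
Let $W_\eps$ and $g_\eps$ be the integrand and the minimizer of Lemma \ref{lem:bochner} for $a=a_\eps$. Set $\rho_\eps=|Dg_\eps|$ and $\theta_\eps=b_\eps(\rho_\eps)$. By \eqref{eq:EL}, $\int(f-g_\eps)=0$.

We have $W_\eps(\xi)\ge(|\xi|-t-\eps)_+^2/(2\eps)$ and, since $|L|\le t$, also $W_\eps(L)\le t^2/2$. Comparing $g_\eps$ with $L$ gives
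\[
\int|g_\eps-f|^2+\frac1\eps\int(\rho_\eps-t-\eps)_+^2\le\int|f-L|^2+t^2.
\]
Hence $g_\eps-L$ is bounded in $W^{1,2}(\T)$ and
\begin{equation}\label{eq:over}
(\rho_\eps-t)_+\to0\quad\text{in }L^2(\T)\text{ as }\eps\to0.
\end{equation}
Along a sequence $\eps\to0$, the maps $g_\eps-L$ converge weakly in $W^{1,2}$ and strongly in $L^2$ to a map $g-L$, and the functions $\theta_\eps$ converge weakly-$*$ in $L^\infty$ to a function $\theta$ with values in $[0,1]$. Clearly $\int(f-g)=0$. By \eqref{eq:over} and weak lower semicontinuity of convex integrals, $|Dg|\le t$.

To prove the first relation in \eqref{eq:theta}, we use \eqref{eq:bochner} with $b\equiv1$:
\[
\eps\int|D^2g_\eps|^2\le\int\langle Dg_\eps,Df-Dg_\eps\rangle\le\frac14\int|Df|^2.
\]
On $\{\rho_\eps\le t\}$ we have $a_\eps(\rho_\eps)=\eps$ and $a_\eps'(\rho_\eps)=0$. There \eqref{eq:EL} reduces, by the chain rule, to $g_\eps-f=\eps\Delta g_\eps$. Outside this set $\theta_\eps=1$. Consequently
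\[
\int(1-\theta_\eps)|f-g_\eps|^2\le n\eps^2\int|D^2g_\eps|^2\le\frac{n\eps}4\int|Df|^2.
\]
Since $|f-g_\eps|^2\to|f-g|^2$ in $L^1$, we conclude that $(1-\theta)|f-g|=0$ almost everywhere.

For the second relation we use \eqref{eq:bochner} with $b=b_\eps$. By the Cauchy--Schwarz inequality,
\[
0\le\int\theta_\eps\rho_\eps(|Df|-\rho_\eps)
=t\int\theta_\eps(|Df|-t)+\int\theta_\eps(\rho_\eps-t)(|Df|-\rho_\eps-t).
\]
Here $\theta_\eps|\rho_\eps-t|\le\eps+(\rho_\eps-t)_+$ tends to zero in $L^2$, and $|Df|-\rho_\eps-t$ is bounded in $L^2$. So the last integral tends to zero, and $\int\theta\,(|Df|-t)\ge0$.

\emph{Step 2: $f\in W^{1,1}_L$.} Let $f_j$ be mollifications of $f$ with radial kernels, so that $f_j\in W^{1,2}_L$ and $f_j-f\to0$ in $W^{1,1}(\T)$. Let $g_j$ and $\theta_j$ be given by Step 1 for $f_j$. The maps $g_j-L$ are uniformly Lipschitz and all have the same mean value. Along a subsequence, $g_j\to g$ uniformly and $\theta_j\to\theta$ weakly-$*$, where $|Dg|\le t$ and $\int(f-g)=0$. Since $|f_j-g_j|\to|f-g|$ and $|Df_j|\to|Df|$ in $L^1$, both relations in \eqref{eq:theta} pass to the limit.

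Finally, suppose that $L=0$ and $f$ is odd in $x_n$. Then so are the maps $f_j$. The minimizers in Step 1 are odd by uniqueness, and oddness is preserved in both limits.
\end{proof}

\section{Monotonicity of the excess}\label{sec:mono}

Let $h\in L^p(\T)$ be non-negative. By Taylor's formula,
\[
\cE_h(\tau)=p(p-1)\int_\tau^\infty\sigma^{p-2}\int_\T(h-\sigma)_+\,dx\,d\sigma.
\]
Thus $\cE_h$ is continuously differentiable on $(0,\infty)$, with
\begin{equation}\label{eq:Eprime}
\cE_h'(\tau)=-p(p-1)\tau^{p-2}\int_{\{h>\tau\}}(h-\tau).
\end{equation}
The integrand in the definition of $\cE_h(\tau)$ is increasing in $h$ and lies between $0$ and $h^p$. Hence
\begin{equation}\label{eq:Ebounds}
(2^p-p-1)\,\tau^p\,|\{h>2\tau\}|\le\cE_h(\tau)\le\int_\T h^p,
\end{equation}
where $2^p-p-1>0$.

The set $E$ in Theorem \ref{thm:sun} need not be a superlevel set of $|Df|$. The sign pattern of $\psi$ allows us to replace it by one without loss.

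\begin{lemma}\label{lem:ode}
Let $t>0$ and $R\ge0$, and let $E\subset\T$ be a measurable set such that $h\le t$ almost everywhere outside $E$,
\[
t\,|E|\le\int_Eh,\qquad\text{and}\qquad\int_Eh^p\le Qt^p|E|+R.
\]
Then, for $q=q(p,Q)$ and $\tau=(1-1/q)t$,
\[
(q-p)\,\cE_h(\tau)+\tau\cE_h'(\tau)\le(q-p)R.
\]
\end{lemma}

\begin{proof}
By the two integral inequalities,
\[
t^p\int_E\psi(h/t)=\int_Eh^p-Qt^p|E|-pQt^{p-1}\int_E(h-t)\le R.
\]
On $E\cap\{h\le\tau\}$ we have $h/t\le\beta$, and so $\psi(h/t)\ge0$. Almost everywhere on $\{h>\tau\}\setminus E$ we have $\beta<h/t\le1$, and so $\psi(h/t)\le0$. Therefore
\[
t^p\int_{\{h>\tau\}}\psi(h/t)\le R.
\]
By \eqref{eq:beta},
\[
(q-p)\,t^p\psi(h/t)=(q-p)h^p-p(q-1)\tau^{p-1}h+q(p-1)\tau^p.
\]
By \eqref{eq:Eprime}, the integral of the right side over $\{h>\tau\}$ is $(q-p)\cE_h(\tau)+\tau\cE_h'(\tau)$.
\end{proof}

\monothm*

\begin{proof}[Proof of Theorem \ref{thm:mono}]
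Let $t>|L|$, and let $g$ and $E$ be given by Theorem \ref{thm:sun} for $f=u$. For a positive integer $N$, let $\chi_N$ be a cutoff function equal to one on $[0,N]^n$ and supported in $[-1,N+1]^n$, with gradient bounded independently of $N$. We apply \eqref{eq:test} with $G=0$ to $\chi_N(g-u)$, divide by $N^n$, and let $N\to\infty$. By periodicity, the part outside $[0,N]^n$ contributes $O(1/N)$. Thus
\[
\int_E|Du|^p\le Q\int_E|Dg|^p\le Qt^p|E|.
\]
Since $|Du|=|Dg|\le t$ almost everywhere outside $E$, Lemma \ref{lem:ode} applies with $R=0$. It says that the derivative of $\tau^{q-p}\cE_{|Du|}(\tau)$ is non-positive at $\tau=(1-1/q)t$.
\end{proof}

\section{Higher integrability}\label{sec:local}

\subsection{Localization}

After multiplication by a cutoff function, the energy comparison of the previous proof holds with an error. We show that this error is smaller, by a fixed power of $t$, than the bound given by the integrability already known. Let
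\[
\gamma=\frac1{6n\,q(p,Q)}.
\]

In this subsection, $B$ is a ball centered at the origin with radius in $[1/8,1/4]$, and $\eta\in C_c^\infty(B)$ is a radial function with $0\le\eta\le1$. We identify $\T$ with $[-1/2,1/2)^n$. For a Sobolev map $u$ on $B$, we regard $\eta u$ as a map on $\T$.

\begin{proposition}\label{prop:local}
Let $p\le s<q(p,Q)$. Suppose that $u$ satisfies \eqref{eq:qmG} in $B$ with $G\in L^p(B)$, and that $\|u\|_{W^{1,s}(B)}\le M$. Let $f=\eta u$ and $h=|Df|$. Then there are constants $C$ and $t_0>1$, depending only on $n$, $p$, $Q$, $s$, $M$, and $\|\nabla\eta\|_\infty$, with the following property. For $t\ge t_0$, the set $E$ given by Theorem \ref{thm:sun} for $f$ and $t$ satisfies
\begin{equation}\label{eq:local}
\int_Eh^p\le Qt^p|E|+\int_{E\cap B}G^p+Ct^{p-s-\gamma}.
\end{equation}
\end{proposition}

\begin{proof}
Let $g$ be the map given by Theorem \ref{thm:sun}. Since $\|h\|_{L^s(\T)}\le C$, inequality \eqref{eq:sun} gives $t|E|\le C|E|^{1-1/s}$. Thus
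\begin{equation}\label{eq:Esmall}
|E|\le Ct^{-s}.
\end{equation}
We choose $t_0>1$ so that $|E|\le1/2$ for $t\ge t_0$. Denote
\[
\Theta=t^{1-s/p}\qquad\text{and}\qquad\delta=t^{-\gamma},
\]
so that the last term in \eqref{eq:local} is $C\delta\Theta^p$. By \eqref{eq:Esmall} and H\"older's inequality,
\begin{equation}\label{eq:mainterms}
\|h\|_{L^p(E)}+\|Du\|_{L^p(E\cap B)}+t|E|^{1/p}\le C\Theta.
\end{equation}

The terms without derivatives are smaller. Since $3\gamma<\min\{1/n,1/s\}$, the Sobolev inequality bounds $u$ in $L^{\hat s}(B)$, where $1/\hat s=1/s-3\gamma$. As $|E|^{3\gamma}\le C\delta^3$, we get
\begin{equation}\label{eq:usmall}
\|u\|_{L^p(E\cap B)}\le C|E|^{\frac1p-\frac1s+3\gamma}\le C\delta^3\Theta.
\end{equation}
The function $|f-g|$ vanishes outside $E$, and hence on at least half of $\T$. By H\"older's inequality and the Sobolev--Poincar\'e inequality with $1/\hat p=1/p-3\gamma$,
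\begin{equation}\label{eq:fgsmall}
\|f-g\|_{L^p(\T)}\le|E|^{3\gamma}\|f-g\|_{L^{\hat p}(\T)}\le C\delta^3\|Df-Dg\|_{L^p(E)}\le C\delta^3\Theta.
\end{equation}

We apply Lemma \ref{lem:weight} to $\varphi=(g-f)/\eta$. Then $S_0=E\cap\{\eta>0\}$ and, by \eqref{eq:fgsmall},
\[
\|\varphi\|_{L^p(S_\delta)}\le C\delta^2\Theta.
\]
Differentiating the identity $\eta(u+\varphi)=g$ gives $\eta(Du+D\varphi)=Dg-(u+\varphi)\otimes\nabla\eta$. Together with $|Dg|\le t$ and \eqref{eq:usmall}, this shows that
\[
\|\eta(Du+D\varphi)\|_{L^p(S_\delta)}\le t|E|^{1/p}+C\delta\Theta.
\]
In view of \eqref{eq:mainterms}, the $p$th power of the right side is at most $t^p|E|+C\delta\Theta^p$. Lemma \ref{lem:weight} and \eqref{eq:mainterms} now yield
\[
\int_{S_0}\eta^p|Du|^p\le Qt^p|E|+\int_{E\cap B}G^p+C\delta\Theta^p+C\delta^{1-p}\delta^{2p}\Theta^p.
\]
Finally, $h=0$ almost everywhere on $\{\eta=0\}$, and $h\le\eta|Du|+|\nabla\eta||u|$ on $B$. By \eqref{eq:mainterms} and \eqref{eq:usmall},
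\[
\int_Eh^p\le\int_{S_0}\eta^p|Du|^p+C\delta\Theta^p.
\]
The last two inequalities give \eqref{eq:local}.
\end{proof}

\subsection{Interior estimates}

Since $\gamma$ does not depend on $s$, finitely many applications of Proposition \ref{prop:local} reach any subcritical exponent.

\inhomthm*

\begin{proof}[Proof of Theorem \ref{thm:inhom}]
We translate and dilate, subtract a constant from $u$, and multiply $u$ and $G$ by a common factor. We may thus assume that $2B=B(0,1/4)$, that $u$ has mean zero on $2B$, and that $\|Du\|_{L^p(2B)}+\|G\|_{L^r(2B)}\le1$. By the Poincar\'e inequality, whose constant does not depend on $m$, we have $\|u\|_{W^{1,p}(2B)}\le C$. We prove that
\begin{equation}\label{eq:goal}
\|u\|_{W^{1,r}(B(0,3/16))}\le C(n,p,Q,r).
\end{equation}
Fix $\eps>0$ so small that $\tilde q=q(p,Q+\eps^p)>r$.

Suppose that $\|u\|_{W^{1,s}(B')}\le M$, where $p\le s<r$ and $B'$ is a ball centered at the origin with radius in $(3/16,1/4]$. Let $B''$ be a smaller concentric ball and let $s'=\min\{r,s+\gamma/2\}$. We claim that $\|u\|_{W^{1,s'}(B'')}$ is bounded in terms of $n,p,Q,r,s,M$, and the two radii.

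Choose a radial cutoff function $\eta\in C_c^\infty(B')$ equal to one on $B''$, and let $h=|D(\eta u)|$. In \eqref{eq:local} we estimate
\[
\int_{E\cap B'}G^p\le\eps^pt^p|E|+\int_{B'\cap\{G>\eps t\}}G^p.
\]
Lemma \ref{lem:ode}, with $Q+\eps^p$ in place of $Q$, then gives
\[
(\tilde q-p)\,\cE_h(\tau)+\tau\cE_h'(\tau)\le C\tau^{p-s-\gamma}+C\int_{B'\cap\{G>\eps\tau\}}G^p
\quad\text{for }\tau\ge t_0.
\]
We multiply by $\tau^{s'-p-1}$ and integrate over $(t_0,T)$, by parts on the left and using Fubini's theorem on the right. Since $p<s'<s+\gamma$, we obtain
\begin{multline*}
(\tilde q-s')\int_{t_0}^T\tau^{s'-p-1}\cE_h(\tau)\,d\tau+T^{s'-p}\cE_h(T)\\
\le t_0^{s'-p}\cE_h(t_0)+C+C\int_{B'}G^{s'}.
\end{multline*}
The right side is bounded by \eqref{eq:Ebounds} and the inequality $s'\le r$. On the left, $\tilde q-s'\ge\tilde q-r>0$. Letting $T\to\infty$ and using \eqref{eq:Ebounds} again, we find
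\[
\int_{t_0}^\infty\tau^{s'-1}|\{h>2\tau\}|\,d\tau\le C.
\]
Hence $\|h\|_{L^{s'}(\T)}\le C$. Since $\eta u$ has compact support in $B'$, the Poincar\'e inequality gives $\|\eta u\|_{W^{1,s'}(B')}\le C$, which proves the claim.

Starting from $s=p$, the claim reaches the exponent $r$ after $\lceil2(r-p)/\gamma\rceil$ steps. Using equally spaced radii between $1/4$ and $3/16$, we obtain \eqref{eq:goal}.
\end{proof}

One more step, now with the exact constant $Q$, gives the endpoint.

\mainthm*

\begin{proof}[Proof of Theorem \ref{thm:main}]
We normalize as in the previous proof, with $G=0$, and let $s=\max\{p,q-\gamma/2\}$. By \eqref{eq:goal}, the norm of $u$ in $W^{1,s}(B(0,3/16))$ is at most $C(n,p,Q)$. Choose a radial cutoff function $\eta\in C_c^\infty(B(0,3/16))$ equal to one on $B=B(0,1/8)$, and let $h=|D(\eta u)|$. By Proposition \ref{prop:local} and Lemma \ref{lem:ode},
\[
\frac{d}{d\tau}\bigl(\tau^{q-p}\cE_h(\tau)\bigr)\le C\tau^{q-s-\gamma-1}\le C\tau^{-1-\gamma/2}
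\quad\text{for }\tau\ge t_0.
\]
The right side is integrable on $(t_0,\infty)$. Therefore $\tau^{q-p}\cE_h(\tau)\le C$ for $\tau\ge t_0$. By \eqref{eq:Ebounds}, we have $|\{h>\lambda\}|\le C\lambda^{-q}$ for $\lambda\ge2t_0$. For smaller $\lambda$ this holds trivially after increasing $C$. As $h=|Du|$ on $B$, the proof is complete.
\end{proof}

\subsection{Estimates at the boundary}

The odd reflection of a quasiminimizer satisfies the energy comparison for odd test maps. This suffices, because the truncation preserves oddness.

\bdrythm*

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
By Theorem \ref{thm:inhom} and compactness, it is enough to show that $u$ is of class $W^{1,r}$ near each boundary point. Let $\eps>0$. By the inequality $|\xi+\xi'|^p\le(1+\eps)|\xi|^p+C_\eps|\xi'|^p$, the map $u-v$ satisfies \eqref{eq:qmG} with constant $(1+\eps)^2Q$ and with a multiple of $G+|Dv|$ in place of $G$. Near a given boundary point, $\partial\Omega$ can be flattened by a $(1+\eps)$-bi-Lipschitz $C^1$ diffeomorphism. This multiplies the constant by at most $(1+\eps)^{2(n+p)}$.

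Since $q(p,\cdot)$ is continuous, we may therefore assume the following, for a slightly larger $Q$ which still satisfies $r<q(p,Q)$. The map $u\in W^{1,p}(B^+,\R^m)$ satisfies \eqref{eq:qmG} in the half-ball $B^+=B(0,1/2)\cap\{x_n>0\}$ with $G\in L^r(B^+)$, and it has zero trace on $\{x_n=0\}$. Extend $u$ as an odd map and $G$ as an even function of $x_n$.

Let $\varphi\in W^{1,p}$ be odd in $x_n$ and compactly supported in $B(0,1/2)$, and set $\varphi_j=\min\{1,(jx_n-1)_+\}\varphi$. Since $\varphi$ has zero trace on $\{x_n=0\}$, Hardy's inequality shows that $\varphi_j\to\varphi$ in $W^{1,p}(B^+)$. The sets $\{\varphi_j\ne0\}$ increase to $\{\varphi\ne0\}\cap B^+$. Applying Lemma \ref{lem:test} to $\varphi_j$, passing to the limit, and reflecting, we see that \eqref{eq:test} holds for $\varphi$.

The proof of Theorem \ref{thm:inhom} uses the hypothesis \eqref{eq:qmG} only through inequality \eqref{eq:test} for the test maps $\zeta_\sigma(g-\eta u)/\eta$. Here $\eta$ and $\zeta_\sigma$ are radial, the odd map $u$ already has mean zero, and $g$ can be chosen odd by Theorem \ref{thm:sun}. All these test maps are then odd, and we conclude that $u\in W^{1,r}(B(0,1/8),\R^m)$.
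\end{proof}

\section{Quasiminimizers with critical integrability}\label{sec:example}

We construct a periodic weight which satisfies \eqref{eq:RH} on all intervals of the line. The method, a fine subdivision toward the endpoints of each interval, is an instance of the homogenization used by Stolyarov and Zatitskiy \cite{SZ21} to transfer sharp constants from an interval to the circle. We give the details, since we need the exact constant $Q$.

\begin{proposition}\label{prop:weight}
Let $q=q(p,Q)$. There is a $1$-periodic function $w\in L^p_{\loc}(\R)$ with $w\ge1$ such that
\begin{equation}\label{eq:wRH}
\fint_Iw^p\le Q\left(\fint_Iw\right)^p
\end{equation}
for every bounded interval $I\subset\R$, and $|\{x\in(0,1)\colon w(x)>\lambda\}|\ge\frac12\lambda^{-q}$ for $\lambda\ge1$.
\end{proposition}

\begin{proof}
\emph{The distribution.} Let $\nu$ be the probability measure on $[1,\infty)$ with density $c\,(y^{-q-1}+y^{-q-2})$. Then $c>q/2$, so $\nu((\lambda,\infty))\ge\frac12\lambda^{-q}$ for $\lambda\ge1$. The $p$th moment of $\nu$ is finite. By \eqref{eq:beta},
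\[
\int_\beta^\infty\psi(s)s^{-q-1}\,ds=\beta^{-q}\left(\frac{\beta^p}{q-p}-\frac{pQ\beta}{q-1}+\frac{(p-1)Q}{q}\right)=0.
\]
Since $\psi<0$ on $(\beta,\beta')$ and $\psi>0$ on $(\beta',\infty)$, it follows that
\[
\int_\beta^\infty\psi(s)s^{-q-2}\,ds=\int_\beta^\infty\psi(s)\left(\frac1s-\frac1{\beta'}\right)s^{-q-1}\,ds<0.
\]
Hence the continuous function
\[
\Gamma(\tau,\sigma)=\int_\sigma^\infty\psi(\beta y/\tau)\,d\nu(y),\qquad\tau,\sigma\ge1,
\]
is negative on the diagonal. By uniform continuity on compact sets, there is a sequence $1=c_0<c_1<\cdots$ tending to infinity such that $c_k\le c_{k-1}/\beta$ and $\Gamma(c_{k-1},c_k)<0$ for all $k\ge1$. Let $t_0=1/\beta$ and $t_k=c_{k-1}/\beta$ for $k\ge1$. Then
\begin{equation}\label{eq:leftover}
\psi(y/t_k)\le0\quad\text{for }k\ge1\text{ and }c_{k-1}\le y\le c_k.
\end{equation}
Let $m_k=\nu([c_k,\infty))$, and let $\nu_k$ be the normalized restriction of $\nu$ to $[c_k,\infty)$. For every $k\ge0$ we have $\int\psi(y/t_k)\,d\nu_k<0$. In other words $A_k<B_k$, where
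\[
A_k=\int\bigl((y/t_k)^p+(p-1)Q\bigr)\,d\nu_k(y),\qquad B_k=pQ\int(y/t_k)\,d\nu_k(y).
\]
Choose $\eps_k>0$ with $(1+\eps_k)A_k\le B_k$.

\emph{The weight.} The intervals of generation $0$ are the intervals $(j,j+1)$, $j\in\Z$. Suppose that $J$ is an open interval of generation $k$. We divide $J$ into consecutive \emph{pieces} $J_i$, $i\in\Z$, which accumulate only at the endpoints of $J$ and satisfy
\[
|J_i|\le\eps_k\dist(J_i,\partial J).
\]
Each piece $J_i$ is split into two intervals. The first is open, has length $(m_{k+1}/m_k)|J_i|$, and is declared to be of generation $k+1$. On the second we define $w$ to be a monotone function whose distribution is the normalized restriction of $\nu$ to $[c_k,c_{k+1})$. All choices are made periodically.

The intervals of generation $k$ cover the proportion $m_k$ of $(0,1)$, and $m_k\to0$. Hence $w$ is defined almost everywhere. By construction, $w$ has distribution $\nu_k$ on each interval of generation $k$ and on each of its pieces. In particular, $w$ has distribution $\nu$ on $(0,1)$.

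\emph{The reverse H\"older inequality.} Suppose first that $J$ has generation $k$ and that $I\subset J$ is an interval sharing an endpoint with $J$. Let $I^-$ be the union of the pieces of $J$ contained in $I$. At most one further piece overlaps $I$, and its length is at most $\eps_k|I^-|$. We estimate the positive terms of $\psi$ on the union of $I^-$ and this piece, and the negative term on $I^-$. This gives
\begin{equation}\label{eq:onesided}
\int_I\psi(w/t_k)\le|I^-|\bigl((1+\eps_k)A_k-B_k\bigr)\le0.
\end{equation}

Now let $I$ be any bounded open interval, and let $k\ge0$ be the least integer such that $I$ is not contained in an interval of generation $k$. If an interval $J$ of generation $k$ meets $I$, then $I\cap J$ shares an endpoint with $J$. The part of $I$ outside the intervals of generation $k$ is a null set if $k=0$. If $k\ge1$, then $I$ lies in an interval of generation $k-1$, and so $c_{k-1}\le w\le c_k$ almost everywhere on this part. By \eqref{eq:leftover} and \eqref{eq:onesided}, we have $\int_I\psi(w/t_k)\le0$. Therefore, by convexity,
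\[
\fint_Iw^p\le Q\left(t_k^p+pt_k^{p-1}\Bigl(\fint_Iw-t_k\Bigr)\right)\le Q\left(\fint_Iw\right)^p.\qedhere
\]
\end{proof}

\sharpthm*

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $w$ be as in Proposition \ref{prop:weight}, let $e\in\R^m$ be a unit vector, and set $u(x)=e\int_0^{x_1}w$. Then $|Du(x)|=w(x_1)$, so only \eqref{eq:qm} remains to be checked.

Let $\varphi\in W^{1,p}(\R^n,\R^m)$ have compact support. We choose a representative which is absolutely continuous on almost every line parallel to the $x_1$-axis. On such a line, $\{\varphi\ne0\}$ is a disjoint union of bounded open intervals $I$ at whose endpoints $\varphi$ vanishes. By \eqref{eq:wRH} and Jensen's inequality,
\[
\int_Iw^p\le Q|I|\left|\fint_I(we+\partial_1\varphi)\right|^p\le Q\int_I|Du+D\varphi|^p.
\]
Summing over the intervals and integrating over the lines gives \eqref{eq:qm} with $\{\varphi\ne0\}$ in place of $\spt\varphi$. On the rest of $\spt\varphi$ we have $D\varphi=0$ almost everywhere, so \eqref{eq:qm} holds as well.
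\end{proof}

\section{Quasiregular curves}\label{sec:curves}

Quasiminimality of quasiregular curves was observed in \cite{Pan20}. To obtain the constant $K$ for the Hilbert--Schmidt energy, we use the Hadamard inequality of Ikonen and Pankka \cite[Lemma 2.1]{IP24}: \emph{for a calibration $\omega\in\Lambda^n\R^m$ and a linear map $A\colon\R^n\to\R^m$,}
\begin{equation}\label{eq:hadamard}
|{\star A^*\omega}|\le n^{-n/2}|A|^n\le\|A\|^n.
\end{equation}

\curvecor*

\begin{proof}[Proof of Corollary \ref{cor:curves}]
Let $F$ be a $K$-quasiregular $\omega$-curve, and let $\varphi\in W^{1,n}(\Omega,\R^m)$ have compact support $S\subset\Omega$. The function $\star F^*\omega$ is a linear combination of $n\times n$ minors of $DF$, and such minors are null Lagrangians on $W^{1,n}$. Hence $\int_SF^*\omega=\int_S(F+\varphi)^*\omega$. By \eqref{eq:hadamard},
\[
\int_S|DF|^n\le Kn^{n/2}\int_SF^*\omega=Kn^{n/2}\int_S(F+\varphi)^*\omega\le K\int_S|DF+D\varphi|^n.
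\]
Thus $F$ is a $K$-quasiminimizer of the $n$-energy, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{thebibliography}{EFG97}

\bibitem[AF84]{AF84}
E.~Acerbi and N.~Fusco.
Semicontinuity problems in the calculus of variations.
\emph{Arch. Rational Mech. Anal.} 86 (1984), 125--145.

\bibitem[A+26]{A+26}
A.~Agazzi, K.~Astala, R.~Ba\~nuelos, et al.
Sharp higher integrability theory, Part I: The $L^p$-norm of the Beurling--Ahlfors transform.
arXiv:2609.28311, 2026.

\bibitem[Ast94]{Ast94}
K.~Astala.
Area distortion of quasiconformal mappings.
\emph{Acta Math.} 173 (1994), 37--60.

\bibitem[Bj\"o06]{Bjo06}
A.~Bj\"orn.
A weak Kellogg property for quasiminimizers.
\emph{Comment. Math. Helv.} 81 (2006), 809--825.

\bibitem[DS90]{DS90}
L.~D'Apuzzo and C.~Sbordone.
Reverse H\"older inequalities: a sharp result.
\emph{Rend. Mat. Appl. (7)} 10 (1990), 357--366.

\bibitem[EFG97]{EFG97}
L.~C. Evans, M.~Feldman, and R.~F. Gariepy.
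Fast/slow diffusion and collapsing sandpiles.
\emph{J. Differential Equations} 137 (1997), 166--209.

\bibitem[EG92]{EG92}
L.~C. Evans and R.~F. Gariepy.
\emph{Measure theory and fine properties of functions}.
CRC Press, 1992.

\bibitem[Geh73]{Geh73}
F.~W. Gehring.
The $L^p$-integrability of the partial derivatives of a quasiconformal mapping.
\emph{Acta Math.} 130 (1973), 265--277.

\bibitem[GG82]{GG82}
M.~Giaquinta and E.~Giusti.
On the regularity of the minima of variational integrals.
\emph{Acta Math.} 148 (1982), 31--46.

\bibitem[GG84]{GG84}
M.~Giaquinta and E.~Giusti.
Quasi-minima.
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 1 (1984), 79--107.

\bibitem[Iko24]{Iko24}
T.~Ikonen.
Quasiregular curves: Removability of singularities.
arXiv:2407.02334, 2024.

\bibitem[IP24]{IP24}
T.~Ikonen and P.~Pankka.
Liouville's theorem in calibrated geometries.
arXiv:2410.02722, 2024.

\bibitem[Kin94]{Kin94}
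J.~Kinnunen.
Sharp results on reverse H\"older inequalities.
\emph{Ann. Acad. Sci. Fenn. Ser. A I Math. Dissertationes} 95 (1994).

\bibitem[Kor92]{Kor92}
A.~A. Korenovskii.
The exact continuation of a reverse H\"older inequality and Muckenhoupt's conditions.
\emph{Math. Notes} 52 (1992), 1192--1201.

\bibitem[LN97]{LN97}
F.~Leonetti and V.~Nesi.
Quasiconformal solutions to certain first order systems and the proof of a conjecture of G.~W. Milton.
\emph{J. Math. Pures Appl.} 76 (1997), 109--124.

\bibitem[Lew93]{Lew93}
J.~L. Lewis.
On very weak solutions of certain elliptic systems.
\emph{Comm. Partial Differential Equations} 18 (1993), 1515--1537.

\bibitem[MS07]{MS07}
O.~Martio and C.~Sbordone.
Quasiminimizers in one dimension: integrability of the derivative, inverse function and obstacle problems.
\emph{Ann. Mat. Pura Appl.} 186 (2007), 579--590.

\bibitem[OP21]{OP21}
J.~Onninen and P.~Pankka.
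Quasiregular curves: H\"older continuity and higher integrability.
\emph{Complex Anal. Synerg.} 7 (2021); arXiv:2006.09340.

\bibitem[OSS26]{OSS26}
Y.~Ouyang, D.~Spector, and C.~B. Stockdale.
A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform.
Preprint, 2026.

\bibitem[Pan20]{Pan20}
P.~Pankka.
Quasiregular curves.
\emph{Ann. Acad. Sci. Fenn. Math.} 45 (2020), 975--990.

\bibitem[SZ21]{SZ21}
D.~Stolyarov and P.~Zatitskiy.
Sharp transference principle for BMO and $A_p$.
\emph{J. Funct. Anal.} 281 (2021), 109085.

\bibitem[Uhl77]{Uhl77}
K.~Uhlenbeck.
Regularity for a class of non-linear elliptic systems.
\emph{Acta Math.} 138 (1977), 219--240.

\end{thebibliography}

\end{document}
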